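\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Boxx}{\operatorname{Box}}

\begin{document}

\title{Typical orbits of rational maps with a critical circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a real rational map of odd degree with exactly two critical points, both real, preserves the measure $dx\,dy/y^2$. When such a map acts on the real circle with an irrational rotation number, its Julia set is the sphere. We prove that it is then conservative and exact, with no condition on the rotation number. This answers Lyubich's questions on typical orbits for these maps. Almost every orbit is dense in the sphere, and yet it is equidistributed on the circle.
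\end{abstract}

\maketitle

\section{Introduction}

Fix an odd integer $d\geq 3$, and let
\begin{equation}\label{E:family}
f(z)=\frac{az^d+b}{cz^d+e}, \qquad a,b,c,e\in\R,\quad ae-bc>0.
\end{equation}
This map restricts to an orientation preserving homeomorphism of the circle $\BS=\R\cup\{\infty\}$, and its two critical points $0$ and $\infty$ lie on $\BS$. The family appears in Milnor's study of bicritical maps \cite{Mil00}. If the rotation number of $f$ on $\BS$ is rational, both critical orbits tend to attracting or parabolic cycles. If it is irrational, the post-critical set is $\BS$ and the Julia set is the whole sphere $\EC$. Every irrational number occurs, as one sees by composing $z^d$ with the rigid rotations of $\BS$.

For rational maps whose Julia set is $\EC$, Lyubich \cite[Section 3]{BL92} asked whether almost every orbit is dense, and whether the map is conservative and ergodic with respect to the area. Here, \textit{conservative} means that there is no \textit{wandering} set of positive area, that is, no such set $W$ for which the sets $f^{-k}(W)$, $k\geq0$, are pairwise disjoint. It is known that either the map is ergodic, or almost every orbit converges to the post-critical set, see \cite{Lyu83} and \cite[Theorem 3.9]{McM94}. Rees \cite{Ree86} found a positive measure set of ergodic maps. Ergodicity and finite invariant densities are now available under weak growth conditions on the derivatives along the critical orbits \cite{GS09,RS14}.

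When the post-critical set is minimal, it may attract a set of positive measure. This happens for some interval maps \cite{BKNS96}, and for some quadratic polynomials \cite{BC12,AL22}. Telling the two possibilities apart usually requires a comparison between the chance of approaching the post-critical set and the chance of moving away from it \cite{AL22}. For the quartic Fibonacci polynomial, zero area has been proved only recently \cite{Zha26}. As far as we know, the question has not been decided for any map \eqref{E:family} with an irrational rotation number. Here we decide it for all of them.

Let $m$ denote the hyperbolic area on the two half planes,
\[dm=\frac{dx\,dy}{y^2},\qquad m(\BS)=0.\]

\begin{thm}\label{T:main-intro}
Every map $f$ in \eqref{E:family} preserves $m$. If the rotation number of $f$ is irrational, then $f$ is conservative and exact, and in particular ergodic, with respect to the area.
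\end{thm}

\begin{cor}\label{C:intro}
If the rotation number of $f$ is irrational, almost every orbit of $f$ is dense in $\EC$. The absolutely continuous $\sigma$-finite invariant measures of $f$ are the constant multiples of $m$. In particular, $f$ has no absolutely continuous invariant probability measure.
\end{cor}

Apart from the Latt\`es examples, we know of no other rational map with Julia set $\EC$ whose invariant density is given by a formula.

By Corollary~\ref{C:intro}, the circle attracts only a set of zero area. Nevertheless, it governs the statistics of almost all orbits. Let $\nu$ denote the unique invariant probability measure of $f:\BS\to\BS$. It has no atoms, and its entropy is zero.

\begin{thm}\label{T:physical-intro}
If the rotation number of $f$ is irrational, then for almost every $z\in\EC$,
\[\frac1N\sum_{k=0}^{N-1}\delta_{f^k(z)}\longrightarrow\nu \quad\text{weakly}.\]
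Moreover, $(f^k)_*\lambda\to\nu$ weakly, for every absolutely continuous probability measure $\lambda$ on $\EC$.
\end{thm}

The proofs apply to all compositions of real M\"obius maps and odd powers, so the number of critical points may be arbitrarily large. See Theorems~\ref{T:main} and \ref{T:physical}, and Corollary~\ref{C:line-field}. We answer Lyubich's questions for this class only. In particular, we do not treat other rational maps with all critical values on an invariant circle.

The invariance of $m$ comes from a classical identity for the cosecant. The same identity underlies Mok's $p$-th root embedding of the disk into the polydisk \cite{Mok12}. To prove conservativity, we count. The first $N$ pre-images of a wandering set have total measure proportional to $N$. For suitable $N$, the part of the sphere available to them has measure $O(N)$, and so they fill a definite share of it.

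Hyperbolic area has recently been used to rule out wandering sets, by a method of Z.~Ye based on the Gauss--Bonnet formula, see \cite{Pet26,Lim26}. Those results concern sets on which the map is injective, and do not apply here. The way we carry density from the circle to a typical point is adapted from the work of Petersen \cite{Pet96} and McMullen \cite{McM98} on Siegel disks. From the theory of circle maps we need only the theorem of Yoccoz and the real bounds of Herman and \'Swi\k{a}tek.

\subsection*{Notations used throughout}
\begin{itemize}
\item $\BH^\pm$ are the upper and lower half planes, and $\BH=\BH^+\cup\BH^-=\EC\setminus\BS$.
\item $\dist$, $\area$, the length $|I|$ of an arc, and the disks $D(z,r)$ refer to the spherical metric $ds=2|dz|/(1+|z|^2)$, for which $\BS$ is the equator.
\item $h(z)=\dist(z,\BS)$ is the latitude of $z$, and $p(z)$ is a point of $\BS$ nearest to $z$.
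\item For a hyperbolic domain $\Omega$, $B_\Omega(z,R)$ is the hyperbolic ball, $A_\Omega$ is the hyperbolic area (in curvature $-1$), and $\delta_\Omega(z)=\dist(z,\EC\setminus\Omega)$.
\item $X\lesssim Y$ means $X\leq CY$, where $C$ may depend on $f$ and on data fixed beforehand, but never on the level $n$, the time $k$, or the point $x\in\BS$. We write $X\asymp Y$ if $X\lesssim Y\lesssim X$.
\end{itemize}

\section{Maps preserving the hyperbolic area}\label{S:class}

\subsection{The class of maps}
Let $\MM$ be the set of rational maps of degree at least $3$ which preserve the orientation of $\BS$ and are finite compositions of
\begin{itemize}
\item M\"obius maps with real coefficients, and
\item the maps $z\mapsto z^\ell$, with $\ell\geq 3$ odd.
\end{itemize}
It contains the maps \eqref{E:family}. Every $f\in\MM$ commutes with complex conjugation, and restricts to a real analytic homeomorphism of $\BS$. All critical values of all iterates of $f$ lie on $\BS$. Hence, if $U\subseteq\BH$ is a simply connected domain, every component of $f^{-k}(U)$ lies in $\BH$ and is mapped conformally onto $U$.

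\begin{prop}\label{P:invariance}
For every $f\in\MM$ and every measurable set $A\subseteq\EC$, $m(f^{-1}(A))=m(A)$.
\end{prop}

\begin{proof}
Real M\"obius maps are hyperbolic isometries of $\BH$, so it is enough to treat $f(z)=z^\ell$. The pre-images of $w=r^\ell e^{i\theta}\in\BH$ are $z_j=re^{i(\theta+2\pi j)/\ell}$, for $0\leq j<\ell$. The density of $f_*m$ at $w$ is
\[\sum_{j=0}^{\ell-1}\frac{1}{|f'(z_j)|^2(\im z_j)^2}
=\frac{1}{\ell^2r^{2\ell}}\sum_{j=0}^{\ell-1}\frac{1}{\sin^2\big((\theta+2\pi j)/\ell\big)}.\]
Since $\ell$ is odd, $2j$ runs once through the residues modulo $\ell$. Applying $1/\sin^2t=\sum_{i\in\mathbb{Z}}(t+\pi i)^{-2}$ to each term, the last sum becomes
\[\ell^2\sum_{i\in\mathbb{Z}}(\theta+\pi i)^{-2}=\ell^2/\sin^2\theta.\]
Thus, the density is $1/(r^{2\ell}\sin^2\theta)=1/(\im w)^2$.
\end{proof}

In terms of the latitude $h$ and the arc length $dp$ on $\BS$, we have $dm=\cos h\,dh\,dp/\sin^2h$. Therefore, for every arc $I\subseteq\BS$ and every $\tau>0$,
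\begin{equation}\label{E:tail}
m\{z \mid p(z)\in I,\ h(z)\geq\tau\}\leq\pi|I|/\tau .
\end{equation}

\subsection{The Julia set}
For the rest of the paper, $f\in\MM$ has degree $d$ and an irrational rotation number $\alpha$. By a theorem of Yoccoz \cite{Yoc84}, a real analytic circle homeomorphism with an irrational rotation number is topologically conjugate to a rotation. So $f:\BS\to\BS$ is minimal and uniquely ergodic, and the post-critical set of $f$ is $\BS$.

\begin{lemma}\label{L:Julia}
The Julia set of $f$ is $\EC$. For every disk $D\subset\EC$, $f^k(D)=\EC$ for all large $k$.
\end{lemma}

\begin{proof}
A regular value in $\BS$ has only one real pre-image, and hence has a pre-image in each half plane. So each half plane contains a component of $f^{-1}(\BH^+)$ and a component of $f^{-1}(\BH^-)$. That is, $f(\BH^\pm)\supseteq\BH$.

Suppose that there is a Fatou component. By Sullivan's theorem there is a periodic one, say $U$. No critical orbit converges to a cycle, so $U$ is a rotation domain, and $\partial U$ lies in the post-critical set $\BS$. Then $U$ contains a half plane, and so $U=f(U)\supseteq\BH$. This contradicts the injectivity of $f$ on $U$. The second statement is a general property of Julia sets, see \cite[Corollary 14.2]{Mil06}.
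\end{proof}

\section{A criterion for full area}\label{S:criterion}

Let $\Omega\subset\EC$ be a simply connected domain whose complement has diameter at least $1$. By the Schwarz lemma and the Koebe $1/4$-theorem, the hyperbolic metric of $\Omega$ is comparable to $ds/\delta_\Omega$, with absolute constants. Since $\delta_\Omega$ is $1$-Lipschitz, integration along geodesics gives
\begin{equation}\label{E:Koebe}
\delta_\Omega(\zeta)\asymp\delta_\Omega(z),\qquad \dist(\zeta,z)\lesssim\delta_\Omega(z),\qquad \forall\,\zeta\in B_\Omega(z,R),
\end{equation}
with constants depending only on $R$. In particular, $A_\Omega\asymp\area/\delta_\Omega(z)^2$ on $B_\Omega(z,R)$.

The next lemma is standard.

\begin{lemma}\label{L:transfer}
For all $R>0$ and $M\geq1$ there is $R'>0$ with the following property. Let $F:V\to\Omega$ be a proper holomorphic map of degree at most $M$ between simply connected hyperbolic domains, and let $z\in V$. Then,
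\begin{itemize}
\item[(a)] the component of $F^{-1}(B_\Omega(F(z),R))$ containing $z$ lies in $B_V(z,R')$;
\item[(b)] for every measurable $Z\subseteq B_\Omega(F(z),R)$, $A_V\big(F^{-1}(Z)\cap B_V(z,R')\big)\geq A_\Omega(Z)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $F$ is a Blaschke product on the unit disk, and $z=F(z)=0$. Choose $L$ with $\tanh^M(L/2)>\tanh(R/2)$, and set $R'=(2M+2)L$. There is a circle about $0$, of hyperbolic radius in $[L,R']$, whose hyperbolic distance from every zero of $F$ is at least $L$. On that circle $|F|>\tanh(R/2)$, which proves (a). The component in (a) is mapped onto $B_\Omega(F(z),R)$, and $F$ does not increase hyperbolic area. This proves (b).
\end{proof}

\begin{defi}\label{D:thick}
A measurable set $E$ is \textbf{thick at} $z$ if there are $R,M,a>0$, integers $k_i\to\infty$, and simply connected hyperbolic domains $V_i$ and $\Omega_i$ with $z\in V_i\subseteq\BH$, such that for all $i$,
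\begin{itemize}
\item[(i)] $f^{k_i}:V_i\to\Omega_i$ is proper, of degree at most $M$;
\item[(ii)] $A_{\Omega_i}\big(E\cap B_{\Omega_i}(f^{k_i}(z),R)\big)\geq a$.
\end{itemize}
\end{defi}

\begin{prop}\label{P:criterion}
If $f^{-1}(E)\subseteq E$, and $E$ is thick at almost every point, then $E$ has full area.
\end{prop}

\begin{proof}
Assume that $E$ is thick at $z$, and let $r_i=\delta_{V_i}(z)$. As $f^{k_i}(D(z,r_i))\neq\EC$, Lemma~\ref{L:Julia} gives $r_i\to0$. By Lemma~\ref{L:transfer}-(b), $A_{V_i}(E\cap B_{V_i}(z,R'))\geq a$. By \eqref{E:Koebe}, there are $C,c>0$, independent of $i$, such that
\[\area(E\cap D(z,Cr_i))\geq cr_i^2.\]
Thus, $z$ is not a density point of $\EC\setminus E$. The Lebesgue density theorem finishes the proof.
\end{proof}

\section{Pull-backs along the circle}\label{S:pull-backs}

\subsection{Real bounds}
Let $q_n$ be the denominators of the convergents of $\alpha$. For $x\in\BS$, the notation $f^{-j}(x)$ refers to the inverse of $f:\BS\to\BS$. Let $I_n(x)$ be the short closed arc between $x$ and $f^{q_n}(x)$, and define
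\[s_n(x)=|I_n(x)|,\qquad N_n=2q_{n+1}.\]
The conjugacy to the rotation shows that $s_n$ is positive and continuous, and tends to $0$ uniformly. For large $n$ and all $x\in\BS$, it also gives $f(I_n(x))=I_n(f(x))$ and the following properties.
\begin{itemize}
\item[(R1)] The arcs $I_n(f^j(x))$, for $0\leq j<q_{n+1}$, have disjoint interiors.
\item[(R2)] The arcs $I_n(f^j(x))$, for $0\leq j<N_n$, cover $\BS$.
\item[(R3)] For every $x_0\in\BS$ there is $0\leq k<N_n$ with $f^k(x)\in I_n(x_0)$.
\end{itemize}
The last one is (R2) for the point $f^{-(N_n-1)}(x_0)$.

\begin{thm}[Herman, \'Swi\k{a}tek \cite{Her87,Swi98}, see also \cite{EdF18}]\label{T:real-bounds}
For every real analytic orientation preserving circle homeomorphism $f$ with an irrational rotation number, there is $C>1$ such that for all large $n$ and all $x$,
\[C^{-1}s_n(x)\leq s_n(f^{-q_n}(x))\leq Cs_n(x).\]
\end{thm}

Let $T_n(x)$ be the interior of the union of the four consecutive arcs $I_n(f^{iq_n}(x))$, for $-2\leq i\leq1$. Then $f(T_n(x))=T_n(f(x))$. By Theorem~\ref{T:real-bounds}, the four arcs have comparable lengths. If $x'\in I_n(x)$, then
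\[I_n(x')\subseteq I_n(x)\cup I_n(f^{q_n}(x)),\qquad I_n(x)\subseteq I_n(f^{-q_n}(x'))\cup I_n(x').\]
It follows that
\begin{equation}\label{E:comparable}
s_n(x')\asymp s_n(x)\asymp|T_n(x)|,\qquad\forall\,x'\in T_n(x).
\end{equation}
We always take $n$ so large that every $T_n(x)$ has length less than $1$ and contains at most one critical value of $f$.

\subsection{Slit domains and boxes}
Consider the simply connected domain
\[\Omega_n(x)=\BH\cup T_n(x).\]
By Theorem~\ref{T:real-bounds}, $\delta_{\Omega_n(x)}\asymp s_n(x)$ on $I_n(x)$. For $K\geq1$, let
\[\Boxx_n(x,K)=\{\zeta\in\EC\mid\dist(\zeta,x)\leq Ks_n(x),\ h(\zeta)\geq s_n(x)/K\}.\]
This set is symmetric with respect to $\BS$.

\begin{lemma}\label{L:box}
For every $K\geq1$ there is $R_K>0$ such that for all large $n$ and all $x\in\BS$,
\begin{itemize}
\item[(a)] $B_{\Omega_n(x)}(x,R_K)$ contains $\Boxx_n(x,K)$, and every $w$ with $p(w)=x$ and $h(w)\leq s_n(x)$;
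\item[(b)] $\Boxx_n(x,K)\cap\BH^\pm$ has hyperbolic diameter less than $R_K$ in $\BH^\pm$;
\item[(c)] on $\Boxx_n(x,K)$ we have $A_{\Omega_n(x)}\asymp m\asymp\area/s_n(x)^2$, with constants depending on $K$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s=s_n(x)$ and $\Omega=\Omega_n(x)$. On the meridian through $x$ we have $\delta_\Omega\gtrsim s$, and everywhere $\delta_\Omega\geq\delta_\BH=h$. Join a point of the box to that meridian along its parallel, and then move along the meridian. The resulting paths have length $\lesssim s$. Integrating $ds/\delta_\Omega$ and $ds/h$ along them gives (a) and (b). On the box, $s/K\leq h\leq\delta_\Omega\lesssim s$, which gives (c).
\end{proof}

\subsection{Pulling back for $N_n$ iterates}
We shall use the following elementary fact. If a simply connected hyperbolic domain $U$ contains at most one critical value of $f$, then every component of $f^{-1}(U)$ is simply connected. Indeed, a finite covering of a punctured disk is a punctured disk.

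\begin{prop}\label{P:pull-back}
There are $M,C_0,c_0>0$ such that the following hold for all large $n$, all $x\in\BS$, and all $0\leq k\leq N_n$. Let $V$ be the component of $f^{-k}(\Omega_n(f^k(x)))$ containing $x$. Then,
\begin{itemize}
\item[(a)] $V$ is simply connected, $V\cap\BS=T_n(x)$, and $f^k:V\to\Omega_n(f^k(x))$ is proper of degree at most $M$;
\item[(b)] $\delta_V(x)\asymp s_n(x)$;
\item[(c)] $f^k\big(D(x,c_0s_n(x))\big)\subseteq D\big(f^k(x),C_0s_n(f^k(x))\big)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $x_j=f^j(x)$ and $\Omega=\Omega_n(x_k)$. For $0\leq j\leq k$, let $V_j$ be the component of $f^{-(k-j)}(\Omega)$ containing $x_j$.

(a) Because $f$ is a homeomorphism of $\BS$, $V_j\cap\BS=T_n(x_j)$. All critical values are real, so $V_j$ contains at most one of them. By descending induction, every $V_j$ is simply connected. The map $f:V_{j-1}\to V_j$ has degree at most $d$, and it has degree $1$ unless $T_n(x_j)$ contains a critical value. By (R1), the closed arcs $I_n$ along $q_{n+1}$ consecutive points of an orbit cover each point at most twice. Hence, the arcs $T_n(x_j)$, for $1\leq j\leq k$, cover each point at most $16$ times. There are at most $2d-2$ critical values, so we may take $M=d^{32(d-1)}$.

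(b) We have $\delta_V(x)\leq|T_n(x)|\lesssim s_n(x)$. The arc $I_n(x_k)$ has uniformly bounded hyperbolic length in $\Omega$. The arc $I_n(x)$ is connected, contains $x$, and is mapped onto $I_n(x_k)$. By Lemma~\ref{L:transfer}-(a), it lies within a uniformly bounded hyperbolic distance of $x$ in $V$. Then \eqref{E:Koebe} gives $s_n(x)\lesssim\delta_V(x)$.

(c) The disk $D(x,\delta_V(x)/2)$ lies in a hyperbolic ball of $V$ about $x$, whose radius is an absolute constant. By the Schwarz lemma, its image lies in the ball of $\Omega$ about $x_k$ with the same radius. Now use (b), and \eqref{E:Koebe} for $\Omega$.
\end{proof}

\section{Pre-images of a wandering set}\label{S:wandering}

In this section, $W\subset\BH$ is a compact wandering set with $m(W)>0$. We let $E$ be a measurable set, symmetric with respect to $\BS$, such that
\[W\subseteq E,\qquad f^{-1}(E)\subseteq E.\]
Constants may depend on $W$. Our goal is to show that $E$ has full area. In Section~\ref{S:typical} we deduce that no such $W$ exists.

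\subsection{Densities in the boxes}

\begin{prop}\label{P:density}
There are $K\geq1$ and $a>0$ such that for all large $n$ and all $x\in\BS$,
\[\area\big(E\cap\Boxx_n(x,K)\big)\geq a\,s_n(x)^2.\]
\end{prop}

\begin{proof}
We first find one box with a definite share of $E$. Let $N=N_n$, and
\[E_n=\bigcup_{0\leq k<N}f^{-k}(W)\subseteq E.\]
The sets in this union are disjoint. By Proposition~\ref{P:invariance},
\begin{equation}\label{E:count}
m(E_n)=N\,m(W).
\end{equation}
For large $n$, none of the disks $D(y,C_0s_n(y))$, $y\in\BS$, meets $W$. By Proposition~\ref{P:pull-back}-(c), $E_n$ is disjoint from every disk $D(x,c_0s_n(x))$. In other words,
\[h(z)\geq c_0s_n(p(z)),\qquad\forall\,z\in E_n.\]

Using (R2), cover $\BS$ by the $N$ arcs $I^j=I_n(f^j(0))$, $0\leq j<N$. By \eqref{E:comparable}, there is $c_1>0$ such that $h(z)\geq c_1|I^j|$ whenever $z\in E_n$ and $p(z)\in I^j$. Set $K_0=2\pi/m(W)$, and
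\[Q^j=\{z\mid p(z)\in I^j,\ c_1|I^j|\leq h(z)\leq K_0|I^j|\}.\]
By \eqref{E:tail}, the set where $p(z)\in I^j$ and $h(z)\geq K_0|I^j|$ has measure at most $m(W)/2$. Therefore,
\[m(E_n)\leq\sum_{j=0}^{N-1}\big(m(E_n\cap Q^j)+m(W)/2\big).\]
Comparing with \eqref{E:count}, we find an index $j$ such that
\begin{equation}\label{E:one-box}
m(E\cap Q^j)\geq m(W)/2.
\end{equation}

Next we spread this estimate around the circle. Given $x\in\BS$, by (R3) there is $0\leq k<N$ with $x'=f^k(x)\in I^j$. By \eqref{E:comparable}, $Q^j\subseteq\Boxx_n(x',K_1)$, for some $K_1$ independent of $n$ and $x$. Let $\Omega=\Omega_n(x')$. Lemma~\ref{L:box} and \eqref{E:one-box} give
\[A_\Omega\big(E\cap B_\Omega(x',R_{K_1})\big)\gtrsim1.\]
Apply Lemma~\ref{L:transfer}-(b) to the map $f^k:V\to\Omega$ of Proposition~\ref{P:pull-back}. Since $f^{-k}(E)\subseteq E$, we obtain $A_V(E\cap B_V(x,R'))\gtrsim1$, with $R'$ independent of $n$ and $x$. Let $s=s_n(x)$. By \eqref{E:Koebe} and Proposition~\ref{P:pull-back}-(b), there are uniform constants $K_2\geq1$ and $a>0$ with
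\[\area\big(E\cap D(x,K_2s)\big)\geq2as^2.\]
The part of $D(x,K_2s)$ where $h<s/K$ has area $O(K_2s^2/K)$. Choose $K\geq K_2$ so that this is at most $as^2$.
\end{proof}

\subsection{Following an orbit towards the circle}

\begin{prop}\label{P:full}
The set $E$ has full area.
\end{prop}

\begin{proof}
Almost every orbit avoids $\BS$. By Proposition~\ref{P:criterion}, it is enough to show that $E$ is thick at every point $z$ whose orbit avoids $\BS$.

First assume that $h(f^k(z))$ does not tend to $0$. Then there are $k_i\to\infty$ such that the points $f^{k_i}(z)$ stay in a compact subset of one half plane, say $\Omega$. By symmetry, $E\cap\Omega$ has positive area. Definition~\ref{D:thick} holds with $\Omega_i=\Omega$, $M=1$, a large $R$, and $V_i$ the component of $f^{-k_i}(\Omega)$ containing $z$.

Now assume that $h(f^k(z))\to0$. For each large $n$, let $k=k(n)$ be the smallest non-negative integer such that
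\[h(f^k(z))\leq s_n\big(p(f^k(z))\big).\]
It exists because $\min s_n>0$, and $k(n)\to\infty$ because $\max s_n\to0$. Define
\[w=f^k(z),\qquad w'=f^{k-1}(z),\qquad x=p(w),\qquad x'=f^{-1}(x)\in\BS.\]
With $K$ from Proposition~\ref{P:density}, let
\[U=B_{\Omega_n(x)}(x,R_K+1),\]
and let $U'$ be the component of $f^{-1}(U)$ containing $w'$. As $U$ contains at most one critical value, $U'$ is simply connected. There are two cases.

\smallskip
{\em Case 1: $U'\cap\BS=\emptyset$.} The component $V$ of $f^{-(k-1)}(U')$ containing $z$ lies in $\BH$, and is mapped conformally onto $U'$. So $f^k:V\to U$ is proper, of degree at most $d$. By Lemma~\ref{L:box}-(a), both $w$ and $\Boxx_n(x,K)$ lie in $B_{\Omega_n(x)}(x,R_K)$. The hyperbolic diameter of this ball in $U$ depends only on $R_K$. Moreover, $A_U\geq A_{\Omega_n(x)}$ on $U$. By Proposition~\ref{P:density} and Lemma~\ref{L:box}-(c),
\[A_U\big(E\cap\Boxx_n(x,K)\big)\gtrsim1.\]
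Thus, $f^k:V\to U$ satisfies (i) and (ii) of Definition~\ref{D:thick}, with constants independent of $n$.

\smallskip
{\em Case 2: $U'\cap\BS\neq\emptyset$.} The arc $T_n(x)$ is a hyperbolic geodesic of $\Omega_n(x)$ through $x$, so $U\cap\BS$ is an arc containing $x$. Its pre-image in $\BS$ is an arc which contains $x'$ and meets $U'$. Hence, $x'\in U'$.

Let $V'$ be the component of $f^{-1}(\Omega_n(x))$ containing $x'$. By Proposition~\ref{P:pull-back}-(a) for one iterate, $V'\subseteq\Omega_n(x')$. Then, Lemma~\ref{L:transfer}-(a) and the Schwarz lemma give
\[w'\in U'\subseteq B_{V'}(x',R')\subseteq B_{\Omega_n(x')}(x',R'),\]
with $R'$ independent of $n$. By \eqref{E:Koebe},
\[\dist(w',x')\lesssim s_n(x'),\qquad\delta_{\Omega_n(x')}(w')\gtrsim s_n(x').\]
We claim that $h(w')\gtrsim s_n(x')$. If $p(w')\notin T_n(x')$, this holds because $h(w')\geq\delta_{\Omega_n(x')}(w')$. If $p(w')\in T_n(x')$, the minimality of $k$ and \eqref{E:comparable} give
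\[h(w')>s_n(p(w'))\asymp s_n(x').\]
Therefore, $w'\in\Boxx_n(x',K')$, for some $K'\geq K$ independent of $n$.

Let $\Omega$ be the half plane containing $w'$. By symmetry, $\Omega$ contains half of the area of $E\cap\Boxx_n(x',K)$. By Proposition~\ref{P:density} and Lemma~\ref{L:box}-(b),(c),
\[A_\Omega\big(E\cap B_\Omega(w',R_{K'})\big)\gtrsim1.\]
Let $V$ be the component of $f^{-(k-1)}(\Omega)$ containing $z$. The conformal map $f^{k-1}:V\to\Omega$ satisfies (i) and (ii) of Definition~\ref{D:thick}, with constants independent of $n$.

\smallskip
Since $k(n)\to\infty$, $E$ is thick at $z$.
\end{proof}

\section{Typical orbits}\label{S:typical}

\subsection{Main theorem}
Recall that $f$ is \textit{exact} if every \textit{tail set} has zero or full area. A tail set is a Borel set $A$ such that for every $k\geq0$, $A=f^{-k}(A_k)$ for some Borel set $A_k$. The following statement contains Theorem~\ref{T:main-intro} and Corollary~\ref{C:intro}, in view of Proposition~\ref{P:invariance}.

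\begin{thm}\label{T:main}
Let $f\in\MM$ have an irrational rotation number. Then,
\begin{itemize}
\item[(a)] $f$ is conservative and exact with respect to the area;
\item[(b)] almost every orbit of $f$ is dense in $\EC$;
\item[(c)] every absolutely continuous $\sigma$-finite invariant measure of $f$ is a constant multiple of $m$;
\item[(d)] if $m(A)<\infty$ and $0<m(B)<\infty$, then for almost every $z$,
\[\lim_{N\to\infty}\frac{\#\{0\leq k<N\mid f^k(z)\in A\}}{\#\{0\leq k<N\mid f^k(z)\in B\}}=\frac{m(A)}{m(B)}.\]
\end{itemize}
\end{thm}

\begin{proof}
Suppose that $f$ is not conservative. Then there is a compact wandering set $W\subset\BH$ of positive area. Its complex conjugate $W^*$ is also wandering. Fix $j\geq0$. The set $f^{-j}(W)\subset\BH$ is compact and wandering, and has positive area. Proposition~\ref{P:full}, applied to this set, shows that
\[E=\bigcup_{k\geq j}f^{-k}(W\cup W^*)\]
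has full area. As $j$ is arbitrary, almost every orbit visits $W\cup W^*$ infinitely often. But an orbit visits each of $W$ and $W^*$ at most once. Hence, $f$ is conservative.

Exactness now follows by a standard density argument. Let $A$ be a tail set of positive area. Since $f$ is surjective, $A_k=f^k(A)$. We claim that
\begin{equation}\label{E:almost-full}
\liminf_{k\to\infty}\area\big(\EC\setminus(A_k\cap A_{k+1})\big)=0.
\end{equation}
By conservativity, almost every orbit returns infinitely often to some compact subset of $\BH$. So there are a density point $z\in A$ and $k_i\to\infty$ such that $f^{k_i}(z)$ converges to a point of $\BH$. Let $D$ be a disk about that point, compactly contained in a half plane. For large $i$, let $g_i$ be the branch of $f^{-k_i}$ on that half plane which sends $f^{k_i}(z)$ to $z$. Let $r_i$ be the distance from $z$ to the complement of the image of $g_i$. By Lemma~\ref{L:Julia}, $r_i\to0$.

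Each $g_i$ is a hyperbolic isometry onto its image. By \eqref{E:Koebe}, $g_i(D)\subseteq D(z,Cr_i)$, and the spherical derivative of $g_i$ on $D$ is comparable to $r_i$. Therefore,
\[\area(D\setminus A_{k_i})\lesssim\area\big(D(z,Cr_i)\setminus A\big)/r_i^2\longrightarrow0.\]
If $f^j(D)=\EC$, then $\EC\setminus A_{k_i+j}\subseteq f^j(D\setminus A_{k_i})$, and the area of this set tends to $0$. Using two consecutive large values of $j$, we obtain \eqref{E:almost-full}.

Let $A$ be any tail set. Then $X=A\setminus f^{-1}(A)$ is a tail set, and $X\cap f^{-1}(X)=\emptyset$. As
\[f^{-(k+1)}(X_k\cap X_{k+1})=f^{-1}(X)\cap X,\]
the sets $X_k$ and $X_{k+1}$ are disjoint for every $k$. By \eqref{E:almost-full}, $X$ has zero area. The same applies to the complement of $A$. So $A=f^{-1}(A)$, and hence $A_k=A$, up to sets of zero area. By \eqref{E:almost-full} again, $A$ has zero or full area. This proves (a).

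An exact map is ergodic. For a conservative ergodic map, almost every orbit visits any given set of positive measure, and there is at most one absolutely continuous $\sigma$-finite invariant measure up to a constant factor. See \cite[Chapter 1]{Aar97}. This gives (b) and (c). Part (d) is Hopf's ratio ergodic theorem \cite[Chapter 2]{Aar97} for the invariant measure $m$.
\end{proof}

\subsection{Statistics and line fields}
The next result contains Theorem~\ref{T:physical-intro}.

\begin{thm}\label{T:physical}
Let $f\in\MM$ have an irrational rotation number, and let $\nu$ be the invariant probability measure of $f:\BS\to\BS$. Then, in the weak topology,
\begin{itemize}
\item[(a)] $\frac1N\sum_{k<N}\delta_{f^k(z)}\to\nu$, for almost every $z\in\EC$;
\item[(b)] $(f^k)_*\lambda\to\nu$, for every absolutely continuous probability measure $\lambda$.
\end{itemize}
\end{thm}

\begin{proof}
Let $A\subset\BH$ be compact, so that $m(A)<\infty$. Since $m(\BH)=\infty$, there are sets $B$ of arbitrarily large finite measure.

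(a) By Theorem~\ref{T:main}-(d), the upper frequency of the visits of almost every orbit to $A$ is at most $m(A)/m(B)$. Hence, it is zero. Exhausting $\BH$ by compact sets, we see that for almost every $z$, every limit of the measures in (a) is supported on $\BS$. Such a limit is invariant, and so it is equal to $\nu$.

(b) By Lin's theorem \cite[Theorem 1.3.3]{Aar97}, exactness implies that
\begin{equation}\label{E:Lin}
\|(f^k)_*\lambda-(f^k)_*\lambda'\|\to0
\end{equation}
in total variation, for any two absolutely continuous probability measures $\lambda$ and $\lambda'$. If $\lambda'$ is the normalised restriction of $m$ to $B$, then $(f^k)_*\lambda'\leq m/m(B)$. It follows that $((f^k)_*\lambda)(A)\to0$. So every limit of the sequence $(f^k)_*\lambda$ is supported on $\BS$. By \eqref{E:Lin} with $\lambda'=f_*\lambda$, every limit is invariant, and hence equal to $\nu$.
\end{proof}

\begin{cor}\label{C:line-field}
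A map $f\in\MM$ with an irrational rotation number carries no measurable invariant line field.
\end{cor}

\begin{proof}
By \cite[Theorem 3.17]{McM94}, if a rational map carries an invariant line field on its Julia set, then either it is a Latt\`es map, or almost every orbit in the Julia set converges to the post-critical set. The former is impossible because the post-critical set $\BS$ is infinite. The latter contradicts Theorem~\ref{T:main}-(b).
\end{proof}

\begin{rmk}
In the proof of conservativity, the special form of $f$ matters only for the count \eqref{E:count}. The rest of the argument works for any rational map of degree at least two which commutes with complex conjugation, has all its critical values on $\BS$, and restricts to a homeomorphism of $\BS$ with an irrational rotation number. For such a map, it would be enough to show that $\sum_{k<N}m(f^{-k}(W))\gtrsim N$ for every compact wandering set $W\subset\BH$ of positive area. We have not proved that inequality outside $\MM$.
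\end{rmk}

\end{document}
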